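# The exceptional set in Goldbach's problem: beyond the square root

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $\delta>0$ such that all but $O(X^{1/2-\delta})$ even integers up to $X$ are sums of two primes. The exponent $1/2$, obtained by Hardy and Littlewood in 1924 from the Generalized Riemann Hypothesis (GRH), had not been improved even under that hypothesis. We do not assume GRH. We use the recently established zero-free half-plane for Dirichlet $L$-functions.

## 1. Introduction

Let $E(X)$ be the number of even $n\le X$ that are not sums of two primes. Under GRH, Hardy and Littlewood [HL] proved $E(X)\ll X^{1/2+\varepsilon}$, and Goldston [Go] refined this to $X^{1/2}(\log X)^3$.

Without GRH, Montgomery and Vaughan [MV] obtained a power saving, Pintz [Pi] the exponent $0.72$, and Zhao [Zh] the exponent $7/10$. Using OpenAI's zero-free half-plane [OAI], Pintz and Althöfer [PA] reached $7/12+\varepsilon$. Li and Liu [LL] then proved the current record
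$$E(X)\ll X^{1/2}(\log X)^{100},$$
and the same bound for differences of primes. A proof of GRH has since been announced (see [Gu, §6.2]). It would make Goldston's bound unconditional, and we do not use it.

We go below the exponent $1/2$. Let $c_q$ be Ramanujan's sum and put $\mathfrak S(n)=\sum_q\mu(q)^2c_q(n)/\varphi(q)^2$, so that $\mathfrak S(n)\gg1$ for even $n$.

**Theorem 1.** *There is an absolute $\delta>0$ such that, for all but $O(X^{1/2-\delta})$ positive integers $n\le X$,*
$$\sum_{a+b=n}\Lambda(a)\Lambda(b)=\mathfrak S(n)n+O(X^{1-\delta}),$$
$$\sum_{a\le X-n}\Lambda(a)\Lambda(a+n)=\mathfrak S(n)(X-n)+O(X^{1-\delta}).$$
*In particular $E(X)\ll X^{1/2-\delta}$, and all but $O(X^{1/2-\delta})$ even $n\le X$ are differences of two primes.*

We do not compute a numerical value of $\delta$.

Write $e(x)=e^{2\pi ix}$ and $\mathbb T=\mathbb R/\mathbb Z$. Fix $w\in C_c^\infty((1/2,2))$ with $w\geq 0$ and $\sum_{i\in\mathbb Z}w(y/2^i)=1$ for $y>0$. Put
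$$\Lambda_P(n)=\sum_{q\le P}\frac{\mu(q)}{\varphi(q)}c_q(n),\qquad S(\alpha)=\sum_n\Lambda(n)w(n/X)e(n\alpha),$$
$$\Delta(\alpha)=\sum_n(\Lambda-\Lambda_P)(n)w(n/X)e(n\alpha).$$
GRH gives $\Delta\ll X^{3/4+\varepsilon}$, which is the source of the exponent $1/2$. We show that values near this size, or larger, carry little $L^2$ mass.

**Theorem 2.** *There is $\eta>0$ such that, for all large $X$ and all $X^{1/3}\le P\le X^{2/5}$,*
$$\int_{\{\alpha\in\mathbb T:\ |\Delta(\alpha)|>X^{3/4-\eta}\}}|\Delta(\alpha)|^2\,d\alpha\le X^{1-\eta}.$$

**Method and credit.** Ye [Ye] bounds an oscillatory sum over primes in three steps:

1. Locate the window of zeros seen by its Mellin transform.
2. Count zeros in that window alone, by zero detection and the Guth–Maynard estimate [GM].
3. Use the zero-free half-plane to turn this count into a power saving.

Section 3 applies this scheme to the windows $\{\chi\bmod q\}\times[-T,T]$ seen by $e(n\alpha)$. In place of the number of zeros we use their additive energy, a device due to Heath-Brown. The idea of tracking the energy and the $L^2$ mass of the same large values appears in [LL]. We find that a counterexample to Theorem 2 must be spread over about $X^{1/2}$ windows, however the windows are chosen.

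Sections 4 and 5 show that a large part of any such counterexample fits into about $X^{2/5}$ windows, which is a contradiction. The main new tool is Theorem 7, an inverse theorem for sets of frequencies that do not grow under dilation. Its proof adapts two ideas from the Fourier uniformity problem: the cycles of Matomäki, Radziwiłł and Tao [MRT], and Walsh's lifting of frequencies to larger scales [W1, W2].

## 2. Preliminaries

### Conventions

We prove Theorem 2 by contradiction, along a sequence $X\to\infty$. "Fixed" means independent of $X$. We write $A\lesssim B$ for $|A|\le X^{o(1)}B$, uniformly over the elements of the sets under discussion. We write $A\approx B$ for $A\lesssim B\lesssim A$, and $m\sim M$ for $M\le m<2M$.

We pass to subsequences freely, finitely many times. Thus any parameter of polynomial size may be assumed to equal $X^{c+o(1)}$ with $c$ fixed. Rapidly decaying integrals are truncated at height $X^{o(1)}$, with error $O(X^{-100})$. "A sufficiently large $L\lesssim1$" is one that exceeds a suitable fixed power of all $X^{o(1)}$ factors met so far.

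### Quoted results

We use the following standard tools from [IK]: the additive and hybrid large sieves, the explicit formula, the approximate functional equation, and Heath-Brown's identity. We also use four further results.

**(Z)** [OAI] No Dirichlet $L$-function vanishes in $\Re s>7/8$. Any fixed constant below $1$ would suffice for us.

**(D)** [HB1, Theorems 1 and 2] The number of zeros $\beta+i\gamma$ with $\beta\ge\sigma\ge1/2$ and $|\gamma|\le T$, over all primitive characters of conductor at most $Q$, is $\ll(Q^2T^{6/5})^{20(1-\sigma)/9+\varepsilon}$. For $\sigma\ge11/14$ it is $\ll(Q^2T)^{2(1-\sigma)+\varepsilon}$.

For the last two results, let $rT\lesssim H\le X$, let $N\le X^{O(1)}$, and let $D(\chi,t)=\sum_{n\sim N}c_n\chi(n)n^{-it}$ with $|c_n|\le1$. Let $W$ be a set of pairs $(\chi,t)$ with $\chi$ primitive modulo $r$ and $|t|\le T$. Assume that the $t$ belonging to each $\chi$ are $1$-separated.

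**(L)** If $|D|\ge V$ on $W$, then
$$|W|\lesssim N^2V^{-2}+H\min(NV^{-2},N^4V^{-6}).$$
This combines the mean value theorem with Huxley's estimate [Hu]. If also $N\ge(rT)^{2/3}$, then the character version of the Guth–Maynard estimate [CGL, Theorem 1.1] gives
$$|W|\lesssim N^2V^{-2}+\big(H^{1/2}N^3+H^{4/3}N^2+HN^{12/5}\big)V^{-4}.$$

**(H)** (Heath-Brown [HB2]; see [CGL, §2] for this form.)
$$\sum_{(\chi,t),(\chi',t')\in W}|D(\chi\overline{\chi'},t-t')|^2\lesssim|W|^2N+|W|N^2+|W|^{5/4}H^{1/2}N.$$

### Reduction to two propositions

Call $\mathcal A\subset\mathbb T$ *heavy* if it is $1/X$-separated and
$$|\Delta|\gtrsim X^{3/4}\text{ on }\mathcal A,\qquad\sum_{\alpha\in\mathcal A}|\Delta(\alpha)|^2\gtrsim X^2.$$
A *representation* of $\alpha$, with *denominator* $q$, is an expression
$$\alpha=\frac aq+\frac\xi X,\qquad(a,q)=1,\qquad q(1+|\xi|)\lesssim X^{1/2}.$$
Every $\alpha$ has one by Dirichlet's theorem. It need not be unique.

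Given a representation, every fraction other than $a/q$ with denominator at most $P$ lies at distance at least $1/(2qP)\gtrsim X^{-9/10}$ from $\alpha$. Poisson summation therefore gives
$$S(\alpha)-\Delta(\alpha)=1_{q\le P}\frac{\mu(q)}{\varphi(q)}X\int w(y)e(\xi y)\,dy+O(1).\tag{1}$$

**Proposition 3.** *Let $\mathcal A$ be heavy, and choose any representation of each of its points. Then, for some $Q\approx X^{1/2}$, there occur $\gtrsim X^{1/2}$ distinct denominators $q\sim Q$.*

**Proposition 4.** *Let $\mathcal A$ be a $1/X$-separated set of $\approx X^{1/2}$ points, with representations whose denominators are distinct and satisfy $q\sim Q\approx X^{1/2}$. Suppose that $|S|\gtrsim X^{3/4}$ on $\mathcal A$. Then some $\gtrsim X^{1/2}$ points of $\mathcal A$ have representations that use only $\lesssim X^{2/5}$ denominators in all.*

*Proof of Theorem 2.* If the theorem is false, choose for each $j$ a counterexample with $\eta=1/j$ and $X\ge j$. Divide $\mathbb T$ into $\lfloor X\rfloor$ equal closed arcs. In each arc meeting $\{|\Delta|>X^{3/4-1/j}\}$, choose a point where $|\Delta|$ is largest. These points split into $O(1)$ sets that are $1/X$-separated, and one of these sets is heavy.

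By Proposition 3 and (1), it has a subset satisfying the hypotheses of Proposition 4. The points supplied by Proposition 4 again form a heavy set. Their new representations contradict Proposition 3. ∎

## 3. Zeros in windows: proof of Proposition 3

### 3.1. Two moment bounds

Passing to a heavy subset, we may assume that $q\sim Q$ and $1+|\xi|\sim T$ for all points. Put $H=QT\lesssim X^{1/2}$. Fix $w_1\in C_c^\infty((0,\infty))$ equal to $1$ on the support of $w$. For $\chi$ primitive modulo $r$, put
$$F(\chi,t)=\sum_n\Lambda(n)\chi(n)w_1(n/X)(n/X)^{-it}-1_{r=1}X\int w_1(y)y^{-it}dy.$$
Put also
$$k(\xi,t)=\frac1{2\pi}\int w(y)e(\xi y)y^{it}\frac{dy}y,$$
so that $w(y)e(\xi y)=\int k(\xi,t)y^{-it}dt$. The second derivative test in the variable $\log y$ gives $k(\xi,t)\ll(1+|\xi|)^{-1/2}$, uniformly in $t$. By integration by parts, $k$ is negligible for $|t|>T'$, for some $T'\approx T$.

Expand $e(an/q)$ in characters and use (1). This gives
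$$\Delta(\alpha)=\frac1{\varphi(q)}\sum_{r\mid q}\ \sum_{\chi\bmod r}^{*}g_q(\chi)\chi(a)\int_{-T'}^{T'}k(\xi,t)F(\chi,t)\,dt+O(X^{2/3+o(1)}),\tag{2}$$
where the star restricts to primitive characters and the Gauss sums satisfy $|g_q(\chi)|\le\sqrt r$. The error covers the $n$ not coprime to $q$, and the main term when $q>P$.

Split $F=\sum_UF_U$ over $U=2^iX^{1/2}$, $i\ge0$. For $i\geq1$, $F_U$ is the part where $U<|F|\le2U$. For $i=0$ it is the part where $|F|\le2U$. Let $\Delta_U$ be the corresponding part of (2). There are $O(\log X)$ levels, so for some $U$ we have $|\Delta_U|\gtrsim|\Delta|$ on a heavy subset. Hence
$$\sum_{\mathcal A}|\Delta_U|^2\gtrsim X^2,\qquad\sum_{\mathcal A}|\Delta_U|^4\gtrsim X^{7/2}.\tag{3}$$

Let $W_r$ be the set of $(\chi,j)$, with $\chi$ primitive modulo $r$ and $j\in\mathbb Z$, such that $F_U(\chi,\cdot)$ is not identically zero on $[j,j+1]\cap[-T',T']$. For a set $W$ of such pairs, let $\mathcal E(W)$ count the quadruples in $W$ with
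$$\chi_1\chi_2=\chi_3\chi_4,\qquad j_1+j_2=j_3+j_4.$$
Let $\mathcal A_q$ be the set of points of $\mathcal A$ with denominator $q$.

**Lemma 5.**
$$\sum_{\mathcal A_q}|\Delta_U|^2\lesssim U^2\sum_{r\mid q}\frac rq|W_r|,\qquad\sum_{\mathcal A_q}|\Delta_U|^4\lesssim\frac{U^4}H\sum_{r\mid q}\frac rq\mathcal E(W_r).$$

*Proof.* By the divisor bound we may treat each $r$ separately. For fixed $a$, the values of $\xi$ are $1$-separated. We use
$$|f(\xi_0)|^p\ll\int_{|\xi-\xi_0|\le1/2}(|f|^p+|f'|^p)\,d\xi\qquad(p=2,4).$$
Differentiation in $\xi$ only replaces $w(y)$ by $2\pi iyw(y)$. So it suffices to bound integrals over $1+|\xi|\asymp T$, summed over all reduced $a\bmod q$.

Two applications of Plancherel's theorem give
$$\int_{\mathbb R}\Big|\int_{-T'}^{T'} k(\xi,t)F_U(\chi,t)\,dt\Big|^2d\xi\ll\int_{-T'}^{T'}|F_U(\chi,t)|^2dt.$$
Orthogonality in $a$ now proves the first bound.

For the second, insert nonnegative smooth dyadic cutoffs $\omega(|\xi|/\Xi)$, where $1+\Xi\asymp T$. Orthogonality imposes $\chi_1\chi_2=\chi_3\chi_4$ and leaves a coefficient of modulus at most $r^2/\varphi(q)^3$. Observe that
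$$|\xi|^{it}k(\xi,t)=\frac1{2\pi}\int w(z/|\xi|)e(\pm z)z^{it}\frac{dz}z.$$
Applying $\xi\partial_\xi$ to this expression only replaces $w(y)$ by $-yw'(y)$, so it preserves the bound $O((1+|\xi|)^{-1/2})$. Integrating by parts twice in $\log|\xi|$, we obtain
$$\int\omega(|\xi|/\Xi)\,k(\xi,t_1)k(\xi,t_2)\overline{k(\xi,t_3)k(\xi,t_4)}\,d\xi\ll\frac{\Xi(1+\Xi)^{-2}}{(1+|t_1+t_2-t_3-t_4|)^2}.$$
The numerators sum to $O(1/T)$. For each $h$, the number of quadruples in $W_r$ with $\chi_1\chi_2=\chi_3\chi_4$ and $j_1+j_2-j_3-j_4=h$ is at most $\mathcal E(W_r)$, by Cauchy–Schwarz. The second bound follows. ∎

Write $U=X^{\sigma+o(1)}$. Suppose first that $\sigma=1/2$. Since $|W_r|\lesssim rT$, each denominator contributes $\lesssim XH\lesssim X^{3/2}$ to the first sum in (3). So $\gtrsim X^{1/2}$ denominators occur. This also forces $Q\approx X^{1/2}$, and the proposition follows.

It remains to exclude $\sigma>1/2$. (Under GRH this case does not arise.)

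### 3.2. The case $\sigma>1/2$ forces large energy

Put $u=1-\sigma$, and let $\widetilde w_1$ be the Mellin transform of $w_1$. The explicit formula gives
$$F(\chi,t)=-\sum_zX^z\widetilde w_1(z-it)+O(\log X),$$
where $z$ runs over the nontrivial zeros of $L(s,\chi)$. Hence each $(\chi,j)\in W_r$ has the following property:
$$L(\beta+i\gamma,\chi)=0\quad\text{for some }\beta\ge\sigma-o(1),\quad|\gamma-j|\lesssim1.\tag{4}$$
By (Z), we have $0<u<1/2$.

Summing Lemma 5 over $q\sim Q$ and using (3), we get
$$\sum_{r<2Q}|W_r|\gtrsim X^{2u},\qquad\sum_{r<2Q}\mathcal E(W_r)\gtrsim HX^{4u-1/2}.\tag{5}$$
By (4) and (D), the first sum is $\lesssim H^{40u/9}$, and it is $\lesssim H^{4u}$ if $u<3/14$. Since $u>0$, it follows that $X=H^{x+o(1)}$ with $2\le x\le20/9$, and that $x=2$ if $u<3/14$.

Since $Q^2T\lesssim X$, the hybrid large sieve gives $\sum_r|W_r|\lesssim X^2/U^2\approx X^{2u}$. The main term subtracted when $r=1$ affects only $\lesssim1$ pairs. Comparing with (5), we find an $r<2Q$ such that
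$$\frac{\mathcal E(W_r)}{|W_r|}\gtrsim H^{1+x(2u-1/2)}\ge H^{\kappa(u)},\qquad
\kappa(u)=\begin{cases}(40u-1)/9,&3/14\le u<1/4,\\4u,&\text{otherwise.}\end{cases}$$
The next lemma contradicts this, and so completes the proof of Proposition 3.

### 3.3. The energy is smaller

**Lemma 6.** *If $W=W_r$ satisfies (4) with $0<u<1/2$, then $\mathcal E(W)\lesssim|W|H^{\kappa(u)-c}$ for some fixed $c>0$.*

*Proof.* **Step 1: zero detection** (compare [Ye, §2]). We claim that $W$ splits into $\lesssim1$ classes as follows. One class has size $\lesssim1$. For each other class there is a polynomial
$$D(\chi,t)=\sum_{n\sim M}c_n\chi(n)n^{-it},\qquad c_n\lesssim1,\qquad H^{1/4}\lesssim M\lesssim H^{1/2},$$
such that every $(\chi,j)$ in the class has $|D(\chi,t)|\gtrsim M^\sigma$ for some $t$ with $|t-j|\lesssim1$.

Fix a small $\varepsilon>0$. Put
$$Y=H^{1/2},\qquad V(s)=\sum_{d\le H^\varepsilon}\mu(d)\chi(d)d^{-s},\qquad c(n)=\sum_{d\mid n,\ d\le H^\varepsilon}\mu(d).$$
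Let $z=\beta+i\gamma$ be the zero in (4). The pairs with $r=1$ and $|\gamma|\le\log^2X$ form the small class. For all other pairs, Mellin inversion and a contour shift give
$$e^{-1/Y}+\sum_{n>H^\varepsilon}\frac{c(n)\chi(n)}{n^z}e^{-n/Y}=\frac1{2\pi i}\int_{(1/2-\beta)}L(z+s,\chi)V(z+s)\Gamma(s)Y^sds+o(1).$$
So either the sum or the integral is $\gg1$.

If the sum is large, some block $n\sim M_0$ with $H^\varepsilon\ll M_0\lesssim Y$ is $\gtrsim1$. Remove the factor $(n/M_0)^{-\beta}$ by Fourier inversion in $\log n$. We obtain a polynomial whose coefficients do not depend on the zero, and which is $\gtrsim M_0^\sigma$ at a point within $\lesssim1$ of $\gamma$.

If the integral is large, then $|L(\frac12+it,\chi)|\gtrsim H^{(\sigma-1/2)/2-\varepsilon}$ for some $t$ within $\lesssim1$ of $\gamma$. The approximate functional equation gives $M_0\lesssim H^{1/2}$ and $t'$ with $|t'-t|\lesssim1$ and
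$$\Big|\sum_{n\sim M_0}\chi(n)n^{-it'}\Big|\gtrsim M_0^{1/2}H^{(\sigma-1/2)/2-\varepsilon}\gtrsim M_0^\sigma H^{-\varepsilon}.$$
The first inequality also forces $M_0\gtrsim H^{\sigma-1/2-2\varepsilon}$.

In either case, raise the polynomial to the least power that has length at least $H^{1/4}$, and select a dyadic block. In the second case this power is $O_\sigma(1)$. This proves the claim with a loss of $H^{O_\sigma(\varepsilon)}$. Now let $\varepsilon\to0$ sufficiently slowly.

**Step 2: four inequalities.** The function $\mathcal E^{1/4}$ is subadditive, being the $L^4$ norm of a Fourier transform. We may therefore assume that $W$ is a single class. Since $\kappa(u)>0$, we may assume that it is not the small class. Write
$$|W|=H^{\rho+o(1)},\qquad\mathcal E(W)/|W|=H^{\lambda+o(1)},\qquad M=H^{\theta+o(1)},$$
so that $1/4\le\theta\le1/2$. We must show that $\lambda<\kappa(u)$.

Let $\nu=\ell\theta$, where $\ell$ is any fixed positive integer, and let $N=M^\ell$. Apply (L) to the dyadic blocks of $D^\ell$, after thinning the evaluation points to a separated set. This gives
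$$\rho\le\max\{2u\nu,\ 1-(1-2u)\nu\},\tag{6}$$
$$\rho\le\max\{2u\nu,\ 1-(2-6u)\nu\},\tag{7}$$
$$\rho\le\max\{\nu/2,\ 1/2,\ 4/3-\nu,\ 1-3\nu/5\}\quad\text{if }u=1/4,\ \nu>2/3.\tag{8}$$

The function $t\mapsto N^{it}D^\ell(\chi,t)$ has bounded frequencies, so it equals its convolution with a fixed Schwartz function. Hence, for some $L\lesssim1$,
$$\int_{-L}^L|D^\ell(\chi,j+v)|^2dv\gtrsim N^{2\sigma}\qquad\text{for all }(\chi,j)\in W.$$
Three members of a quadruple counted by $\mathcal E(W)$ determine the fourth. Therefore
$$\mathcal E(W)N^{2\sigma}\lesssim\int_{-L}^L\sum_{W^3}|D^\ell(\chi_1\chi_2\overline{\chi_3},\,j_1+j_2-j_3+v)|^2dv.$$
Absorb $\chi_1,j_1,v$ into the coefficients and apply (H). We obtain
$$\lambda\le\max\{2\rho,\ \rho+\nu,\ 5\rho/4+1/2\}-(1-2u)\nu.\tag{9}$$

**Step 3: the case $\rho\le2u$.** Some multiple $\nu$ of $\theta$ lies in $[1/2,1)$. For this $\nu$, (9) gives
$$\lambda\le\max\{4u-(1-2u)/2,\ 2u+2u\nu,\ 7u/2\}<4u.$$
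If $3/14\le u<1/4$, use instead a multiple in $[2/5,4/5]$. Then
$$\lambda\le\max\{(24u-2)/5,\ 18u/5,\ (33u+1)/10\}<(40u-1)/9.$$

**Step 4: the case $\rho>2u$.** Let $\nu$ be the largest multiple of $\theta$ that is at most $1$. Then $\nu>2/3$. Since $\rho>2u\nu$, the second entries of (6) and (7) both bound $\rho$. In particular (6) forces $\nu<1$. Also
$$5\rho/4+1/2\le\tfrac14(2\rho)+\tfrac34(\rho+\nu).$$
So (9) gives $\lambda\le\max(\lambda_1,\lambda_2)$, where
$$\lambda_1=2\rho-(1-2u)\nu,\qquad\lambda_2=\rho+2u\nu.$$

* If $u\ge1/4$, then (6) gives $\lambda_1\le2-3(1-2u)\nu<4u$.
* If $u>1/4$, then (6) gives $\lambda_2\le1+(4u-1)\nu<4u$.
* If $u=1/4$, then (8) gives $\lambda_2\le\max\{\nu,\ (1+\nu)/2,\ 4/3-\nu/2,\ 1-\nu/10\}<1=4u$.
* If $u<1/4$, then (7) gives $\lambda_1\le2-(5-14u)\nu<(28u-4)/3$ and $\lambda_2\le1-(2-8u)\nu<(16u-1)/3$. Both right sides are less than $(40u-1)/9$, which is at most $\kappa(u)$.

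In every case $\lambda<\kappa(u)$. ∎

## 4. An inverse theorem for dilations

In this section $R,M\ge X^c$ for some fixed $c>0$, and
$$RM^2\lesssim X\le Y\le X^{O(1)}.$$
A pair $(\mathcal A,\mathcal B)$ of subsets of $\mathbb T$ is a *configuration at scale $Y$* if:

* $\mathcal A$ is $1/Y$-separated and $|\mathcal A|\approx R$;
* $\mathcal B$ is $M/Y$-separated and $|\mathcal B|\lesssim R$;
* for every $\alpha\in\mathcal A$ there are $\gtrsim M$ integers $m\sim M$, called *good*, with $\operatorname{dist}(m\alpha,\mathcal B)\lesssim M/Y$.

The basic example is $\mathcal A=\mathcal B=\{a/q:a\bmod q\}$ with $q\approx R$.

**Theorem 7.** *Let $(\mathcal A,\mathcal B)$ be a configuration at scale $Y$. There is a set $\mathcal Q$ of $\lesssim R/M+M$ positive integers $q\lesssim R$ such that $\gtrsim R$ points $\alpha\in\mathcal A$ satisfy $\|q\alpha\|\lesssim R/Y$ for some $q\in\mathcal Q$.*

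We lift the configuration to a much larger scale, and there we count cycles.

### 4.1. Counting coincidences

**Lemma 8.** *Let $1\le L\lesssim1$ and $LM\le Z\le X^{O(1)}$. Let $\mathcal U\subset\mathbb T$ be $1/Z$-separated, and put*
$$n_{\mathcal U}(m,m')=\#\{(x,x')\in\mathcal U^2:\|mx-m'x'\|\le LM/Z\}.$$
*Then*
$$\sum_{m\sim M}n_{\mathcal U}(m,m)\lesssim|\mathcal U|M+\frac{|\mathcal U|^2M^2}Z,\qquad\sum_{m,m'\sim M}n_{\mathcal U}(m,m')\lesssim|\mathcal U|M^2+\frac{|\mathcal U|^2M^3}Z.$$

*Proof.* Let $f(h)=\sum_{x\in\mathcal U}e(hx)$. Majorizing by a Fejér kernel of order $J\asymp Z/(LM)$ gives
$$n_{\mathcal U}(m,m')\ll J^{-1}\sum_{|i|<J}\big(|f(mi)|^2+|f(m'i)|^2\big).$$
Separate the term $i=0$, and use the divisor bound and the large sieve for the rest:
$$\sum_{m\sim M}\sum_{|i|<J}|f(mi)|^2\lesssim M|\mathcal U|^2+\sum_{|h|\le2MJ}|f(h)|^2\ll M|\mathcal U|^2+Z|\mathcal U|.$$
Both bounds follow. ∎

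**Lemma 9.** *Every configuration has a set $G$ of $\gtrsim RM$ triples $(\alpha,m,b)$, with $\alpha\in\mathcal A$, $m\sim M$, $b\in\mathcal B$ and $\|m\alpha-b\|\lesssim M/Y$, in which $(\alpha,m)$ determines $b$ and $(b,m)$ determines $\alpha$.*

*Proof.* Choose one $b$ for each good pair $(\alpha,m)$. This gives $\gtrsim RM$ triples. By Lemma 8 with $\mathcal U=\mathcal A$ and $Z=Y$, there are $\lesssim RM$ ordered pairs of triples with the same $(b,m)$. By Cauchy–Schwarz, $\gtrsim RM$ distinct pairs $(b,m)$ occur. Keep one triple for each. ∎

We regard $(\alpha,m,b)\in G$ as an edge from $\alpha$ to $b$ with label $m$.

### 4.2. Lifting

**Lemma 10.** *Let $(\mathcal A,\mathcal B)$ be a configuration at scale $Y$. There are a configuration $(\mathcal A',\mathcal B')$ at scale $YM$, positive integers $p<2M$ and $d\lesssim1$, and an injection $\mathcal A'\to\mathcal A$, $\gamma\mapsto\alpha$, such that $p\gamma=d\alpha$ in $\mathbb T$.*

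*Proof.* Take $G$ from Lemma 9. Let $\epsilon\approx M/Y$, with $\epsilon\ge M/Y$, bound $\|m\alpha-b\|$ on $G$. Let $\Pi(\alpha)$ be the set of labels of edges at $\alpha$.

*Choice of two labels.* For $b\in\mathcal B$ and $l\sim M$, let $v(b,l)$ count the edges $(\alpha,m,b)$ with $l\in\Pi(\alpha)$. Two applications of Cauchy–Schwarz give
$$\sum_{b,l}v(b,l)=\sum_\alpha|\Pi(\alpha)|^2\gtrsim RM^2,\qquad\sum_{b,l}v(b,l)^2\gtrsim RM^3.$$
Let $\mathcal P(m,m')$ be the set of pairs $(\alpha,\alpha')$ such that $(\alpha,m,b),(\alpha',m',b)\in G$ for some $b$. The last bound says that
$$\sum_{m,m'\sim M}\ \sum_{(\alpha,\alpha')\in\mathcal P(m,m')}|\Pi(\alpha)\cap\Pi(\alpha')|\gtrsim RM^3.$$
Within $\mathcal P(m,m')$, the point $\alpha$ determines $\alpha'$. So each inner sum is $\lesssim RM$. It is therefore $\gtrsim RM$ for $\gtrsim M^2$ pairs $(m,m')$.

Let $n_{\mathcal B}(m,m')$ count the $(b_1,b_2)\in\mathcal B^2$ with $\|mb_1-m'b_2\|\le8M\epsilon$. Lemma 8 with $Z=Y/M$ gives
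$$\sum_{m,m'}n_{\mathcal B}(m,m')\lesssim RM^2+R^2M^4/Y\lesssim RM^2.$$
Here we used the hypothesis $RM^2\lesssim Y$. It follows that only $\lesssim M^2/L$ pairs have $n_{\mathcal B}(m,m')>LR$ or $\gcd(m,m')>L$.

Taking $L\lesssim1$ sufficiently large, we can choose $m,m'$ with these three properties:

* $d=\gcd(m,m')\lesssim1$;
* $n_{\mathcal B}(m,m')\lesssim R$;
* $\gtrsim R$ pairs $(\alpha,\alpha')\in\mathcal P(m,m')$ satisfy $|\Pi(\alpha)\cap\Pi(\alpha')|\gtrsim M$.

From now on we consider only these pairs $(\alpha,\alpha')$.

*Construction of $\mathcal A'$.* Put $p=m'/d$ and $p'=m/d$. These integers are coprime and $\approx M$. Since $\|m\alpha-m'\alpha'\|\le2\epsilon$, Bézout's identity provides real representatives $y,y'$ of $d\alpha,d\alpha'$ with $|p'y-py'|\le2\epsilon$. Put $\gamma=y/p\bmod1$. Then
$$p\gamma=d\alpha,\qquad\|p'\gamma-d\alpha'\|\lesssim1/Y.\tag{10}$$
If two such points $\gamma,\tilde\gamma$ are within $1/(YM)$ of each other, then $\|d(\alpha-\tilde\alpha)\|\le2/Y$. For given $\alpha$ this allows $O(d)$ choices of $\tilde\alpha$. So we can select a $1/(YM)$-separated set $\mathcal A'$ of $\approx R$ of the points $\gamma$.

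*Construction of $\mathcal B'$.* Let $\gamma\in\mathcal A'$ and $l\in\Pi(\alpha)\cap\Pi(\alpha')$, with edges $(\alpha,l,b_1)$ and $(\alpha',l,b_2)$. The triangle inequality gives $\|mb_1-m'b_2\|\le8M\epsilon$. So only $\lesssim R$ pairs $(b_1,b_2)$ occur. By (10), the point $z=l\gamma$ satisfies
$$\|pz-db_1\|\lesssim M/Y,\qquad\|p'z-db_2\|\lesssim M/Y.$$

These conditions determine $z$ to within $\lesssim1/Y$. Indeed, let $\zeta\in\mathbb R$ represent the difference of two solutions, and let $i,i'$ be the integers nearest to $p\zeta,p'\zeta$. Then $|p'i-pi'|\lesssim M^2/Y\lesssim1/R$, so $p'i=pi'$. Thus $p\mid i$, and $\|\zeta\|\lesssim M/(pY)\approx1/Y$.

Hence all the points $l\gamma$ lie in $\lesssim R$ arcs of length $\lesssim1/Y$. Let $\mathcal B'$ be a maximal $1/Y$-separated subset of these points. Then $|\mathcal B'|\lesssim R$, and $(\mathcal A',\mathcal B')$ is a configuration at scale $YM$. ∎

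### 4.3. Proof of Theorem 7

Suppose that the theorem holds for the lifted configuration. If $\|q\gamma\|\lesssim R/(YM)$, then $\|dq\alpha\|=\|pq\gamma\|\lesssim R/Y$. So the theorem holds for the original configuration, with $d\mathcal Q$ in place of $\mathcal Q$.

Fix $k$ with $M^k\ge R^2$, and put $Z=(2M)^k$. After a fixed number of lifts, we may assume that $Y\ge Z^3$.

*Half of the points are close to rationals.* Define the height
$$\operatorname{ht}(\alpha)=\min_{q\ge1}\max(q,\,Y\|q\alpha\|).$$
Let $\mathcal A_1$ consist of the $\lceil|\mathcal A|/2\rceil$ points of largest height. Apply Lemma 9 to $(\mathcal A_1,\mathcal B)$, and let $A$ be the $\mathcal A_1\times\mathcal B$ matrix that counts edges. Its largest singular value is at least $|G|/(|\mathcal A_1||\mathcal B|)^{1/2}\gtrsim M$. So the number of closed walks of length $2k$ starting in $\mathcal A_1$ is
$$\operatorname{tr}\big((AA^{\mathsf T})^k\big)\gtrsim M^{2k}\approx Z^2.$$

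A walk is determined by its initial point $\alpha_0$ and its labels $m_1,m_1',\dots,m_k,m_k'$. Its successive points in $\mathcal A_1$ satisfy $\|m_i\alpha_{i-1}-m_i'\alpha_i\|\lesssim M/Y$. For a closed walk, telescoping shows that the integer $h=\prod m_i-\prod m_i'$ satisfies
$$|h|\le Z,\qquad\|h\alpha_0\|\lesssim Z/Y.\tag{11}$$
By the divisor bound, each $h$ arises from $\lesssim Z$ label sequences. So $\gtrsim Z$ pairs $(\alpha_0,h)$ satisfy (11). Only $\lesssim R\le Z^{1/2}$ of them have $h=0$.

Fix a real representative of $\alpha_0$. Let $h,h'\ne0$ satisfy (11), and let $i,i'$ be the integers nearest to $h\alpha_0,h'\alpha_0$. Then $|hi'-h'i|\lesssim Z^2/Y\le1/Z$, so $i/h=i'/h'$. Write this common value as $a/q$ in lowest terms. Then $h=lq$ for an integer $l$, and $\|h\alpha_0\|=|l|\,|q\alpha_0-a|$. By (11), $|l|\lesssim Z/\operatorname{ht}(\alpha_0)$.

It follows that $\sum_{\alpha\in\mathcal A_1}1/\operatorname{ht}(\alpha)\gtrsim1$. So some point of $\mathcal A_1$ has height $\lesssim R$. By the choice of $\mathcal A_1$, so does every point of $\mathcal A_0=\mathcal A\setminus\mathcal A_1$. Each $\alpha\in\mathcal A_0$ therefore has a reduced fraction $a/q$ with
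$$q\lesssim R,\qquad|q\alpha-a|\lesssim R/Y.$$
Let $\mathcal Q$ be the set of these denominators.

*There are few denominators.* For each $q\in\mathcal Q$ with $q>2M$, choose one corresponding $\alpha$. Only $\lesssim M/L$ integers $m\sim M$ have $\gcd(m,q)>L$. So, for a sufficiently large $L\lesssim1$, there are $\gtrsim M$ good $m$ with $\gcd(m,q)\le L$.

The resulting fractions $ma/q$ are distinct modulo $1$, and each lies within $\lesssim MR/Y$ of $\mathcal B$. Any one fraction arises from at most $L$ values of $q$. Distinct fractions with denominators $\lesssim R$ are $\gtrsim R^{-2}$ apart, whereas $MR/Y\le R^{-3}$. So distinct fractions lie near distinct points of $\mathcal B$. Therefore
$$M\cdot\#\{q\in\mathcal Q:q>2M\}\lesssim|\mathcal B|\lesssim R,$$
and $|\mathcal Q|\lesssim R/M+M$. ∎

## 5. Proof of Proposition 4

Write the points as $\alpha_q=a_q/q+\xi_q/X$, where $\xi_q\lesssim1$. By hypothesis, $\sum_q|S(\alpha_q)|\gtrsim X^{5/4}$.

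*Finding a factor of suitable size.* Apply Heath-Brown's identity, with the Möbius variables at most $(2X)^{1/5}$, and subdivide dyadically. We find a sum
$$S'(\alpha)=\sum_{n_i\sim N_i}f_1(n_1)\cdots f_J(n_J)\,w(n_1\cdots n_J/X)\,e(\alpha n_1\cdots n_J)$$
with $J\le10$, $\prod N_i\asymp X$ and $\sum_q|S'(\alpha_q)|\gtrsim X^{5/4}$. Each $f_i$ is $1$, $\log$, or $\mu$ restricted to $[1,(2X)^{1/5}]$.

Suppose that $N_i\ge X^{1/4+c}$ for some $i$ and some fixed $c>0$. Then $f_i$ is $1$ or $\log$. Summing over $n_i$ first, by partial summation, gives
$$S'(\alpha_q)\lesssim\sum_{l\ll X/N_i}\min\big(X/l,\ \|a_ql/q\|^{-1}\big)\lesssim X/q+X/N_i+q\lesssim X^{1/2}+X^{3/4-c}.$$
This is a contradiction. So $M=\max N_i$ satisfies
$$X^{1/10}\ll M\lesssim X^{1/4}.$$

Put $N=X/M$. Remove $w$ by Mellin inversion, and choose one value of the Mellin variable after summing over $q$. We obtain a single polynomial $B(\theta)=\sum_{n\ll N}b_ne(n\theta)$, with $b_n\lesssim1$, such that
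$$\sum_q\sum_{m\sim M}|B(m\alpha_q)|\gtrsim X^{5/4}.\tag{12}$$
By the large sieve,
$$\sum_{\theta\in\mathcal U}|B(\theta)|^2\lesssim N^2\qquad\text{for every }1/N\text{-separated set }\mathcal U.\tag{13}$$

*The sum (12) is spread over many pairs.* Consider the pairs $(q,m)$ with $\gcd(q,m)\sim K$. There are $\lesssim QM/K$ of them. The point $m\alpha_q$ lies within $\lesssim1/N$ of the fraction $ma_q/q$, whose reduced denominator is at most $2Q/K$.

Each fraction arises from $O(K)$ pairs. Indeed, there are $O(K)$ choices for $q$, each $q$ has just one numerator $a_q$, and $m$ is then determined because $q>2M$.

So an arc of length $1/N$ contains $\lesssim K(1+Q^2/(K^2N))$ of the points $m\alpha_q$, counted with multiplicity. By (13),
$$\sum_{\gcd(q,m)\sim K}|B(m\alpha_q)|^2\lesssim XN\Big(\frac1K+\frac KM\Big).\tag{14}$$
By Cauchy–Schwarz, these pairs contribute $\lesssim X^{5/4}(K^{-2}+M^{-1})^{1/2}$ to (12). Hence the dyadic range of $K$ that contributes most has $K\lesssim1$.

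In that range there are $\lesssim QM$ terms. Their sum is $\gtrsim X^{5/4}$, and by (14) the sum of their squares is $\lesssim XN$. Discard the terms below half the average and apply Cauchy–Schwarz. We find $\gtrsim X^{5/2}/(XN)\approx QM$ pairs with
$$|B(m\alpha_q)|\gtrsim X^{3/4}/M.\tag{15}$$

*Applying the inverse theorem.* Let $\mathcal B$ be a maximal $1/N$-separated subset of the points $m\alpha_q$ in (15). By (13),
$$|\mathcal B|\lesssim N^2M^2X^{-3/2}=X^{1/2}.$$
There are $\gtrsim X^{1/2}$ points $\alpha_q$ that satisfy (15) for $\gtrsim M$ values of $m$. Together with $\mathcal B$, they form a configuration at scale $X$ with $R=X^{1/2}$. The condition $RM^2\lesssim X$ holds because $M\lesssim X^{1/4}$.

Theorem 7 gives a set $\mathcal Q$ of $\lesssim R/M+M\lesssim X^{2/5}$ integers $q'\lesssim X^{1/2}$, such that $\gtrsim X^{1/2}$ of our points satisfy $\|q'\alpha\|\lesssim X^{-1/2}$ for some $q'\in\mathcal Q$. Each such point has a representation whose denominator divides $q'$. The divisor bound completes the proof. ∎

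## 6. Proof of Theorem 1

We return to ordinary asymptotic notation. We may assume that $\eta\le1/10$ in Theorem 2. Take $P=X^{7/20}$.

Write $\Lambda_P(n)=\sum_\theta\lambda_\theta e(n\theta)$, where $\theta=a/q$ runs over reduced fractions modulo $1$ with $q\le P$, and $\lambda_\theta=\mu(q)/\varphi(q)$. These fractions are $P^{-2}$-separated, and $\sum\lambda_\theta^2\ll\log X$. The large sieve gives
$$\sum_{n\le Y}\Lambda_P(n)^2\ll(Y+P^2)\log X.\tag{16}$$

Put
$$\Phi(\alpha)=\sum_{n\le X}(\Lambda-\Lambda_P)(n)e(n\alpha),\qquad\Psi(\alpha)=\sum_{n\le X}(\Lambda+\Lambda_P)(n)e(n\alpha).$$
Then $\|\Psi\|_2^2\ll X\log X$.

Decompose $\Phi$ using the weights $w(n/Y)$, where $Y$ runs over the powers of $2$ in $[1,2X]$. For $Y\ge X^{9/10}$ we have $Y^{1/3}\le P\le Y^{2/5}$, so Theorem 2 applies at scale $Y$. The pieces with $Y<X^{9/10}$ are bounded in $L^2$ by (16) and Chebyshev's estimate. The restriction $n\le X$ is convolution with a kernel of $L^1$ norm $O(\log X)$. Hence $\Phi=\Phi_1+\Phi_2$ with
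$$\|\Phi_1\|_2^2\ll X^{1-\eta}\log^4X,\qquad\|\Phi_2\|_\infty\ll X^{3/4-\eta}\log X.$$

For $n\le X$, the $n$th Fourier coefficient of $\Phi\Psi$ is
$$\sum_{a+b=n}\big(\Lambda(a)\Lambda(b)-\Lambda_P(a)\Lambda_P(b)\big).$$
By Cauchy–Schwarz, every coefficient of $\Phi_1\Psi$ is $O(X^{1-\eta/2}\log^3X)$. By Parseval, the squared moduli of the coefficients of $\Phi_2\Psi$ sum to $O(X^{5/2-2\eta}\log^3X)$. So only $O(X^{1/2-\eta})$ of the latter coefficients exceed $X^{1-\eta/3}$ in modulus.

Summing geometric series gives
$$\sum_{a+b=n}\Lambda_P(a)\Lambda_P(b)=(n-1)\sum_{q\le P}\frac{\mu(q)^2c_q(n)}{\varphi(q)^2}+O\Big(\sum_{\theta\ne\theta'}\frac{|\lambda_\theta\lambda_{\theta'}|}{\|\theta-\theta'\|}\Big).$$
The error is $O(P^2\log^2X)$. Since $|c_q(n)|\le\gcd(q,n)$, the sum over $q$ is $\mathfrak S(n)+O(X^\varepsilon/P)$. This proves the first formula of Theorem 1, with $\delta=\eta/3$. The second follows in the same way, with $\Re(\Phi\overline\Psi)$ in place of $\Phi\Psi$.

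Proper prime powers contribute $O(X^{1/2}\log^3X)$ to either sum. So, for large $X$, every non-exceptional even $n\in(X/2,X]$ is a sum of two primes. Summing over dyadic ranges gives $E(X)\ll X^{1/2-\delta}$. Likewise, every non-exceptional even $n\le X/2$ is a difference of two primes, and we replace $X$ by $2X$. ∎
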